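\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\fb}{\mathfrak b}
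\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\tv}[1]{|#1|_{\mathrm v}}
\newcommand{\scal}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{A non-Gaussian scaling limit of the KPZ equation\\
with anomalous dynamic exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the KPZ equation in dimensions $d\ge3$ at small fixed coupling. The
noise is Gaussian, its time-integrated covariance decays like $|x|^{-\kappa}$,
and its Fourier mode $k$ has a memory of duration $|k|^{-\kappa}$. For $\kappa$
close to $2$, on either side, we show that every stable zero of an explicit
one-loop function gives rise to a scaling limit with dynamic exponent $z=\kappa$.
The centred height converges in probability, without passing to subsequences, to
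a self-similar field which is not Gaussian and depends neither on the viscosity
nor on the microscopic cutoff. The associated directed polymer converges as well.
It is superdiffusive for $\kappa<2$ and subdiffusive for $\kappa>2$. The proof
constructs a non-trivial attractive fixed point of an exact renormalisation group.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This article is concerned with the Kardar--Parisi--Zhang (KPZ) equation
\begin{equation}\label{e:KPZ}
\partial_t h=\tfrac\nu2\bigl(\Delta h+|\nabla h|^2\bigr)+\beta\xi
\end{equation}
on $\R^d$ with $d\ge3$, where $\nu>0$ is the viscosity, $\beta>0$ the coupling
constant and $\xi$ a centred Gaussian noise. The prediction of \cite{KPZ},
extended to correlated noises in \cite{MHKZ}, is that the large scales of $h$ are
governed by a fixed point of the renormalisation group. One fixed point is the
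Edwards--Wilkinson model, which is Gaussian and has dynamic exponent $z=2$. Much
of the interest of the equation lies in the others, which should be non-Gaussian,
have $z\ne2$, and be insensitive to the viscosity. In dimension one, convergence
to such a limit was proved in \cite{QS,Vir}.

In higher dimensions, the scaling limits that we know of all have $z=2$. For
short-range noise and small $\beta$ the limit is Gaussian
\cite{MU,DGRZ,CNN,LZ}. Gerolla, Hairer and Li \cite{GHL24}, building on
\cite{GHL23}, showed that it is still Gaussian for white-in-time noise with spatial
covariance $|x|^{-\kappa}$, $\kappa\in(2,d)$, and that the convergence then holds
in probability. At $\kappa=2$, the corresponding multiplicative heat equation has
measure-valued solutions \cite{MT}; see \cite{DHL} for logarithmically attenuated
noise and \cite{CRW} for the free energy. In $d=2$, a limit for the height in the
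critical window, where the coupling tends to zero, is obtained in \cite{BCC}. For
$\kappa<2$ the nonlinearity is relevant and the polymer is known to be
superdiffusive \cite{Lac}, but no scaling limit is known.

We construct scaling limits of \eqref{e:KPZ} with $z\neq2$ in every dimension
$d\ge3$. They appear when the noise of \cite{GHL24} is given a self-similar memory,
which may be arbitrarily weak.

\begin{assumption}\label{a:noise}
The noise is stationary, with covariance
\[
\E[\xi(t,x)\xi(0,0)]=\int_{\R^d}e^{\ii k\cdot x}\hat R(t,k)\chi(k)^2\,dk\;,\qquad
\hat R(t,k)=|k|^{2\kappa-d}\varrho(|k|^\kappa t)\;.
\]
Here $\varrho=\varrho_0\delta+\varrho_1$ is positive definite, $\varrho_0\ge0$ is
a constant, and $\varrho_1$ is an even function with
$|\varrho_1(t)|\le Ce^{-c|t|}$. The cutoff $\chi\colon\R^d\to[0,1]$ is radial,
Lipschitz and supported in the unit ball, and $\chi(0)=1$.
\end{assumption}

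Let $\xi^0$ be the noise obtained by formally taking $\chi\equiv1$. The integral
of its covariance over time is a multiple of $|x|^{-\kappa}$, and for
$\varrho=\delta$ it is a multiple of the limiting noise of \cite{GHL24}. The
function $h_\eps(t,x)=h(t/\eps^\kappa,x/\eps)$ solves
\begin{equation}\label{e:rescaled}
\partial_th_\eps=\tfrac12\nu\eps^{2-\kappa}\bigl(\Delta h_\eps+|\nabla h_\eps|^2\bigr)
+\beta\xi^\eps\;,\qquad h_\eps(0,\cdot)=h_0\;,
\end{equation}
if $h$ starts from $h_0(\eps\,\cdot)$, where $\xi^\eps$ has the cutoff
$\chi(\eps k)$. We couple these noises by applying the Fourier multiplier
$\chi(\eps k)$ to $\xi^0$. The solution is understood in the Cole--Hopf sense,
\begin{equation}\label{e:FK}
h_\eps(t,x)=\log\bE\exp\Bigl(h_0(x+\omega_t)+\beta\int_0^t\xi^\eps(t-s,x+\omega_s)\,ds\Bigr)\;,
\end{equation}
where under $\bE$ the path $\omega$ is a Brownian motion from $0$ with diffusivity
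$\nu\eps^{2-\kappa}$.

The possible limits are read off from the function
\[
\Phi(\nu)=\frac{|\mathbb S^{d-1}|}{2d}\,\nu\int_0^\infty s^2\varrho_1(s)e^{-\nu s/2}\,ds\;.
\]

\begin{assumption}\label{a:zero}
We are given $\sigma\in\R$, a compact interval $I\subset(0,\infty)$ and an interior
point $\nu_*$ of $I$. It is the only solution of $\Phi=\sigma$ in $I$, and
$\Phi'(\nu_*)>0$. The parameters $\kappa$ and $\beta$ satisfy
$1-2/\kappa=\sigma\beta^2$.
\end{assumption}

For example, take $\varrho(t)=\delta(t)+\frac\vartheta2e^{-|t|}$ with
$\vartheta\ge-1$ and $\vartheta\ne0$. The spectral density then differs from that
of the white-in-time noise by a factor between $1$ and $1+\vartheta$, and
\[
\Phi(\nu)=\frac{\vartheta|\mathbb S^{d-1}|}{2d}\,\frac{\nu}{(1+\nu/2)^3}\;.
\]
If $0<\sigma/\vartheta<4|\mathbb S^{d-1}|/(27d)$, then $\Phi=\sigma$ has two
solutions $\nu_-<1<\nu_+$. For $\vartheta<0$ one has $\kappa<2$, and can take
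$\nu_*=\nu_+$ and any $I\subset(\nu_-,\infty)$ around it. For $\vartheta>0$ one has
$\kappa>2$, and can take $\nu_*=\nu_-$ and any $I\subset(0,\nu_+)$ around it.

Write $c_\eps(t)$ for the value of $\E h_\eps(t,0)$ when $h_0=0$. We can now state
the main theorem.

\begin{theorem}\label{t:main}
Let $d\ge3$ and let Assumptions~\ref{a:noise} and~\ref{a:zero} hold. There is
$\beta_0>0$ such that, for all $\beta\in(0,\beta_0)$, $\nu\in I$,
$h_0\in C_b(\R^d)$, $t>0$ and $\varphi\in C_c(\R^d)$, the limit
\[
H(t,\varphi)=\lim_{\eps\to0}\scal{h_\eps(t,\cdot)-c_\eps(t),\varphi}
\]
exists in $L^r(\Omega)$ for every $r<\infty$. It has the following properties.
\begin{enumerate}
\item As a function of $\xi^0$, it depends neither on $\nu\in I$ nor on $\chi$.
\item For $h_0=0$ and $\lambda>0$, the family
$H(\lambda^\kappa t,\lambda^{-d}\varphi(\cdot/\lambda))$ has the same law as the
family $H(t,\varphi)$.
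\item For $h_0=0$ and $\varphi\ge0$ not identically zero, $H(t,\varphi)$ is neither
constant nor Gaussian.
\end{enumerate}
The constant $\beta_0$ depends only on $d,\varrho,\sigma,I$ and the Lipschitz
constant of $\chi$.
\end{theorem}

Neither $\beta$ nor $\kappa$ depends on $\eps$, so this describes the large scales
of one fixed equation. For $\kappa<2$ it is also a vanishing viscosity limit for
\eqref{e:rescaled}. To our knowledge it is the first convergence theorem for the
KPZ equation in a dimension greater than one with a dynamic exponent other than $2$.

General initial conditions are handled through the polymer measure
$\mu^\eps_{t,x}$, which is the law of $\omega$ tilted by the exponential in
\eqref{e:FK} with $h_0=0$. Our second result shows that its wandering exponent is
$1/\kappa$.

\begin{theorem}\label{t:polymer}
In the setting of Theorem~\ref{t:main}, let $F$ be a bounded continuous function of
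the values of $\omega$ at finitely many times in $[0,t]$. Then $\mu^\eps_{t,x}(F)$
converges in probability as $\eps\to0$, to a limit independent of $\nu$ and $\chi$.
As $\beta\to0$, this limit tends in probability to the expectation of $F$ for a
Brownian motion with diffusivity $\nu_*$.
\end{theorem}

The proofs have two ingredients. By scaling we may take $t=1$. Averaging
\eqref{e:FK} over the noise produces the self-interacting path measure
\begin{equation}\label{e:Q}
Q^\eps(d\omega)\propto\exp\Bigl(\beta^2\iint_{0<s<s'<1}\int
e^{\ii k\cdot(\omega_{s'}-\omega_s)}\hat R_1(s'-s,k)\chi(\eps k)^2\,dk\,ds\,ds'\Bigr)
\mathbf P(d\omega)\;,
\end{equation}
where $\hat R_1$ is defined like $\hat R$, with $\varrho_1$ in place of $\varrho$.
The first ingredient is the convergence of $Q^\eps$, which we obtain from an
attractive fixed point of a renormalisation map.

The second ingredient allows us to take logarithms. Fix a large integer $M$ and let
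$\xi^\eps_\ell$ consist of the modes $|k|\le M^{\ell/\kappa}$ of $\xi^\eps$. For
$\tau\in[0,1]$, set
\begin{equation}\label{e:Z}
Z^\tau_\ell(x;F)=Q^\eps\bigl(F\,e^{\beta X-\frac12\beta^2\E X^2}\bigr)\;,\qquad
X(\omega)=\int_0^\tau\xi^\eps_\ell(1-s,x+\omega_s)\,ds\;.
\end{equation}
We omit $\tau$ when $\tau=1$, $F$ when $F=1$, and $x$ when it plays no role. For a
step function $p\colon[0,1)\to\R^d$, let $e_p(\omega)=\exp(\ii\int_0^1p\cdot d\omega)$
and let $\tv p$ be the sum of the sizes of the jumps of $p$. Finally, put
$\tau_\ell=M^{-\lfloor\ell/2\rfloor}$ and $\Lambda=2^{1/100}$.

\begin{theorem}\label{t:factor}
If $M$ is large and $\beta$ is then taken small enough, one has
\[
\bigl\|Z_{\ell+1}(e_p)\,Z^\tau_\ell-Z_\ell(e_p)\,Z^\tau_{\ell+1}\bigr\|_{L^2(\Omega)}
\lesssim\Lambda^\ell\,2^{-\ell/4}\,e^{\tv p}\;,
\]
uniformly over $\eps\in(0,1]$, $\ell\ge0$, $\tau\in\{\tau_\ell,1\}$ and $p$.
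\end{theorem}

In other words, one more shell of high modes multiplies the partition function by a
factor which is almost insensitive to what the path does at macroscopic times. This
plays the part of the homogenisation theorem of \cite{GHL24}, although in our
setting the factors do not tend to $1$.

\begin{remark}
The mechanism is as follows. Memory breaks Galilean invariance, so the noise
renormalises the diffusivity of the annealed path. Measured in the units natural
for the noise at time scale $t$, this diffusivity follows
\[
\frac{d\nu}{d\log t}=\beta^2\nu\bigl(\sigma-\Phi(\nu)\bigr)+O(\beta^4)\;.
\]
At a stable zero, the path spreads exactly as fast as the noise decorrelates.
Non-rigorous renormalisation group studies of \eqref{e:KPZ} with temporal
correlations include \cite{MHKZ,Str}, and fields with a correlation time
$|k|^{-z}$ are classical in turbulent transport \cite{AM}.
\end{remark}

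\begin{remark}
Measures like \eqref{e:Q} were used in \cite{GRZ,Muk} for faster decaying
correlations, where they have Brownian limits. Splitting a renormalisation map into
running constants and a contracting remainder goes back to \cite{BY}, and was used
to construct a non-Gaussian fixed point in \cite{BMS}. The decomposition into
irreducible time intervals is as in the lace expansion \cite{BS}. The height is also
approximated by logarithms of coarse-grained partition functions in \cite{BCC}. For
diffusions in static self-similar environments, anomalous scaling was obtained by a
different renormalisation scheme in \cite{ABK1,ABK2}.
\end{remark}

\begin{remark}
The result is perturbative, since $\beta$ and $\kappa-2$ are small, and it uses that
the same exponent governs the decay of the covariance and the duration of the
memory. Noise that is exactly white in time has $\Phi\equiv0$ and is not covered.
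For $\kappa<2$ it is expected to lead to a strong coupling fixed point, about which
we prove nothing.
\end{remark}

\subsubsection*{Structure of the article}
Section~\ref{s:annealed} constructs the renormalisation map and proves the
convergence of $Q^\eps$. Section~\ref{s:factor} extends the map to four interacting
replicas and proves Theorem~\ref{t:factor}. Theorems~\ref{t:main}
and~\ref{t:polymer} are deduced in Section~\ref{s:proofs}.

\section{Analysis of the annealed polymer}\label{s:annealed}

\subsection{Notations and conventions}

We write $g=\beta^2$ and $\zeta=1/\kappa$, so that $1-2\zeta=\sigma g$, and
$\|\cdot\|_r$ for the norm of $L^r(\Omega)$. We choose first a large integer $M$,
then a large number $A$, and finally $g$ small. In particular, we always have
$\frac12M^{-1/2}\le M^{-\zeta}\le2M^{-1/2}\le\frac14$. Constants $c,C$ are
independent of $M$ and $A$. Constants $C_M$ may depend on $M$, and those implicit in
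$\lesssim$ and $O(\cdot)$ may depend on both. None of them depends on $g$, $\eps$ or
the scale. Enlarging $I$ slightly, we may assume that $\nu$ is at a fixed positive
distance from its endpoints.

\paragraph{Levels.}
Let $N\ge0$ be such that $\eps^\kappa\le M^{-N}<M\eps^\kappa$. At \emph{level} $j$,
where $-1\le j\le N$, the unit of time is $M^{j-N}$ and the unit of length is
$M^{\zeta(j-N)}$. The measure $\hat R(s-s',k)\,ds\,ds'\,dk$ has the same expression
at all levels, while the cutoff becomes $\chi(\eps_jk)$ with
$M^{-\zeta(j+1)}<\eps_j\le M^{-\zeta j}$. A \emph{block} is an interval $[a,a+1)$
with integer endpoints. Two times are \emph{neighbours} if they lie in the same
block or in adjacent blocks.

\paragraph{Momentum paths.}
We work throughout with four replicas $\omega=(\omega^1,\dots,\omega^4)$, taking
values in $\R^D$ with $D=4d$. For $k\in\R^d$, the vector $k^{[i]}\in\R^D$ has $k$ in
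the $i$th slot and zero elsewhere. A \emph{momentum path} on $[a,b)$ is a
right-continuous step function $p\colon[a,b)\to\mathbb C^D$ with $|\im p|<1$.
Functions of $p$ are always assumed measurable, and holomorphic in the values of $p$
when the jump times are fixed. For such a function we set
\[
\|F\|=\sup_pe^{-\tv p}|F(p)|\;.
\]
Call $F$ \emph{symmetric} if it is invariant under permutations of the replicas and
under the action of $O(d)$ on each of them. On constant paths $q$, we then have
$F(q)=F(0)+\fb(F)\,q\cdot q+O(|q|^3)$ for a number $\fb(F)$. The dot product is
bilinear.

\paragraph{Families.}
A \emph{family} is an array $F=(F_{a,b})_{0\le a<b}$, with integer indices, in which
$F_{a,b}$ is a function of a momentum path on $[a,b)$. Families are multiplied as
triangular matrices,
\[
(FF')_{a,b}(p)=\sum_{a<c<b}F_{a,c}(p|_{[a,c)})\,F'_{c,b}(p|_{[c,b)})\;,\qquad
\|F\|_A=\sum_{n\ge1}A^n\sup_a\|F_{a,a+n}\|\;.
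\]
This norm is submultiplicative, and we drop the subscript when it equals $A$. Let
$\cA$ be the Banach algebra of symmetric, translation invariant families, for which
we write $F_n=F_{0,n}$. The Brownian family $G_\nu\in\cA$ has only entries of length
one, given by $\exp(-\frac\nu2\int p\cdot p)$. It is bounded and holomorphic for
$\nu$ in a complex neighbourhood of any compact subset of $(0,\infty)$. Finally, let
$\cK\subset\cA$ be the kernel of $\fl=(\fl_0,\fl_1,\fl_2)$, where
\[
\fl_0(F)=\sum_nF_n(0)\;,\qquad\fl_1(F)=\sum_n(n-1)F_n(0)\;,\qquad
\fl_2(F)=\sum_n\fb(F_n)\;.
\]

\subsection{One renormalisation step}\label{s:step}

In the units of level $j\ge0$, consider the family
\begin{equation}\label{e:P}
P^{(j)}_{a,b}(p)=\gamma_je^{-\alpha_j(b-a)}\,
\bE\exp\Bigl(\ii\int_a^bp\cdot d\omega+U^{(j)}_{a,b}\Bigr)\;.
\end{equation}
Here $U^{(j)}_{a,b}$ is the sum over the four replicas of the exponent in
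\eqref{e:Q}, restricted to pairs $s<s'$ in $[a,b)$ which are neighbours at level $j$.
The constants $\alpha_j,\gamma_j$ will be chosen recursively. At level $-1$ we take
$U=0$, $\alpha=0$ and $\gamma=1$. Define the \emph{irreducible part} $S^{(j)}$ by
\[
1+P^{(j)}=(1-S^{(j)})^{-1}\;.
\]
Then $S^{(-1)}=G_{\nu_{-1}}$ with $\nu_{-1}=\nu\eps_{-1}^{2-\kappa}=\nu+O(g)$. At the
other end, $S^{(N)}_1(p)/S^{(N)}_1(0)$ is the characteristic functional of
$(Q^\eps)^{\otimes4}$.

Suppose that the irreducible part at some level is $S=G_\nu+K$ with $K\in\cK$. We
pass to the next level in three operations.

\paragraph{(a) Decimation.}
For $p$ on $[a,b)$, let $\tilde p(s)=M^{-\zeta}p(s/M)$ and
\begin{equation}\label{e:flat}
S^\flat_{a,b}(p)=\sum\bigl(S_{c_0,c_1}\cdots S_{c_{r-1},c_r}\bigr)(\tilde p)\;.
\end{equation}
The sum runs over all $Ma=c_0<\dots<c_r=Mb$ such that none of $c_1,\dots,c_{r-1}$ is
a multiple of $M$. Thus $S^\flat$ is the irreducible part of the family
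$P_{Ma,Mb}(\tilde p)$. If $K=0$, then $S^\flat=G_{\bar\nu}$ with
$\bar\nu=M^{\sigma g}\nu$.

\paragraph{(b) Adding the new pairs.}
The new interaction has the form
$\sum_i\int e^{\ii k\cdot(\omega^i_{s'}-\omega^i_s)}\fm(ds,ds',dk)$. We allow any
complex measure $\fm$ which is carried by neighbours $s<s'$, is invariant under
integer time shifts and under $O(d)$, and satisfies
\[
\|\fm\|=\int_{s\in[0,1)}e^{2|k|}\,|\fm|(ds,ds',dk)<\infty\;.
\]
Multiplying a path measure by the contribution of the pairs in $[c,c+1)$ transforms
its characteristic functional by
\[
(\cU_cF)(p)=\sum_{i=1}^4\int_{c\le s<s'<c+1}F\bigl(p+k^{[i]}\mathbf 1_{[s,s')}\bigr)\,
\fm(ds,ds',dk)\;.
\]
Define $\cU'_c$ in the same way from the pairs $s<c\le s'$. These operators commute
and have norm at most $4\|\fm\|$. In each product of irreducible parts, write
$e^{\cU'_c}=1+(e^{\cU'_c}-1)$ at every junction $c$, and cut wherever the term $1$
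is chosen. This shows that the new irreducible part is
\begin{equation}\label{e:sharp}
S^\sharp_{a,b}=\sum_{\Gamma}\ \prod_{a\le c<b}e^{\cU_c}\prod_{c\in\Gamma}(e^{\cU'_c}-1)
\prod_{\substack{a<c<b\\c\notin\Gamma}}e^{\cU'_c}\,
\bigl[S^\flat_{a,c_1}S^\flat_{c_1,c_2}\cdots S^\flat_{c_r,b}\bigr]\;,
\end{equation}
where $\Gamma=\{c_1<\dots<c_r\}$ ranges over all sets of integers in $(a,b)$,
including the empty set.

\paragraph{(c) Normalisation.}
Multiplying the full family by $\gamma e^{-\alpha(b-a)}$ turns its irreducible part
into
\begin{equation}\label{e:gauge}
S'=\gamma S^\alpha\bigl(1-(1-\gamma)S^\alpha\bigr)^{-1}\;,\qquad
S^\alpha_{a,b}=e^{-\alpha(b-a)}S^\sharp_{a,b}\;.
\end{equation}
We choose $(\alpha,\gamma,\nu')$ near $(0,1,\bar\nu)$ so that $K'=S'-G_{\nu'}$
belongs to $\cK$.

\begin{proposition}\label{p:step}
The map $(\nu,K,\fm)\mapsto(\alpha,\gamma,\nu',K')$ is well defined, holomorphic and
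bounded on a complex neighbourhood of $I\times\{0\}\times\{0\}$. The neighbourhood
and the bound do not depend on $g$. For $\nu\in I$,
\begin{enumerate}
\item $\nu'(\nu,K,0)=\bar\nu$ and $K'(\nu,0,0)=0$;
\item $\|\partial_KK'(\nu,0,0)\|\le\frac14$;
\item $\displaystyle\partial_\fm\nu'(\nu,0,0)\,\fm=-\frac{\bar\nu^2}d\int_{s\in[0,1)}
(s'-s)^2|k|^2e^{-\bar\nu(s'-s)|k|^2/2}\,\fm(ds,ds',dk)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Expand \eqref{e:flat} for $S^\flat_n$, and collect the terms whose non-Brownian
factors are $K_{l_1},\dots,K_{l_r}$, in this order. They have at most $2^{Mn}$
placements, and the Brownian factors contribute at most $C^{Mn}$. Each of the $n-1$
interior multiples of $M$ must lie strictly inside the interval of a non-Brownian
factor. Hence the sum of these terms
\begin{equation}\label{e:count}
\text{has norm at most }C_M^n\prod_i\|K_{l_i}\|\;,\quad
\text{and vanishes unless }\sum_il_i\ge2(n-1)\;.
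\end{equation}
For $\|K\|\le\frac12$, this gives $\|S^\flat_n\|\le2C_M^nA^{-2(n-1)}$. If $A$ is
large, operation (a) is therefore bounded and holomorphic with values in the norm
$\|\cdot\|_{4A}$. If $e^{8\|\fm\|}\le2$, then \eqref{e:sharp} gives
\[
\|S^\sharp\|_{2A}\le\sum_{r\ge0}\bigl(e^{4\|\fm\|}-1\bigr)^r\|S^\flat\|_{4A}^{r+1}\;,
\]
so that (b) is bounded and holomorphic for small $\fm$. In the same way,
\eqref{e:gauge} is holomorphic with values in $\cA$ for $(\alpha,\gamma)$ near $(0,1)$.

Write $G=G_{\bar\nu}$. At $S^\sharp=G$ and $(\alpha,\gamma,\nu')=(0,1,\bar\nu)$, the
variation of $K'$ is
\begin{equation}\label{e:var}
\dot K'=\dot S^\sharp-\dot\alpha\,G+\dot\gamma\,(G-G^2)-\dot\nu'\,\partial_\nu G\;.
\end{equation}
We have
\[
\fl(G)=(1,0,-\bar\nu/2)\;,\qquad\fl(G-G^2)=(0,-1,\bar\nu/2)\;,\qquad
\fl(\partial_\nu G)=(0,0,-1/2)\;.
\]
These vectors are independent, so the implicit function theorem determines
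$(\alpha,\gamma,\nu')$ holomorphically, with
\begin{equation}\label{e:counter}
\dot\alpha=\fl_0(\dot S^\sharp)\;,\qquad\dot\gamma=\fl_1(\dot S^\sharp)\;,\qquad
\dot\nu'=-2\fl_2(\dot S^\sharp)-\bar\nu(\dot\alpha+\dot\gamma)\;.
\end{equation}
By uniqueness, the three constants are real for the families \eqref{e:P}.

(i) The second identity is clear. For the first, take $K$ and a constant path $q$
small. By Rouch\'e's theorem, $1-\sum_nS_n(q)y^n$ has exactly one zero $y(q)$ in
$|y|\le3/2$, and it is simple. Hence $P_n(q)/P_{n+1}(q)\to y(q)$. The condition
$K\in\cK$ gives $\log y(q)=\frac\nu2q\cdot q+O(|q|^3)$. When $\fm=0$, the new family is
$\gamma e^{-\alpha n}P_{Mn}(M^{-\zeta}q)$, so the new zero is
$e^\alpha y(M^{-\zeta}q)^M$. Comparing quadratic terms yields
$\nu'=M^{1-2\zeta}\nu=\bar\nu$.

(ii) By \eqref{e:counter}, $|\dot\gamma|\le A^{-2}\|\dot S^\sharp\|$ and
$|\dot\alpha|+|\dot\nu'|\le CA^{-1}\|\dot S^\sharp\|$. Thus \eqref{e:var} gives
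$\|\dot K'\|\le C\|\dot S^\sharp\|$, with $C$ independent of $M$ and $A$. The claim now
follows from Lemma~\ref{l:linear} below.

(iii) Here $\dot S^\sharp_1=\cU_0G$ and $\dot S^\sharp_2=\cU'_1G^2$, and the other
entries vanish. On constant paths, $\dot S^\sharp_n(q)=e^{-n\bar\nu q\cdot q/2}u_n(q)$
with
\[
(u_1+u_2)(q)=\sum_{i=1}^4\int_{s\in[0,1)}e^{-\bar\nu(s'-s)(|k|^2/2+k\cdot q^i)}\,
\fm(ds,ds',dk)\;.
\]
Formula \eqref{e:counter} reduces to $\dot\nu'=-2\fb(u_1+u_2)$. It remains to expand
in $q$ and use the rotation invariance of $\fm$.
\end{proof}

For a family $F$, let $\cD F$ be the sum of the terms in \eqref{e:flat} in which
exactly one factor is taken from $F$ and all the others from $G_\nu$. This is the
linearisation of (a).

\begin{lemma}\label{l:linear}
For $\nu\in I$ and $K\in\cK$, one has $\|\cD K\|\le(CM^{-1/2}+C_MA^{-1/3})\|K\|$.
\end{lemma}

\begin{proof}
Consider the contribution of $K_l$ to $(\cD K)_n$. It vanishes unless $l\ge2(n-1)$.
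Apart from $(n,l)=(1,1)$ and $(2,2)$, this forces $l-n\ge n/3$. By \eqref{e:count},
all other pairs together contribute at most $\sum_n(C_MA^{-1/3})^n\|K\|$.

For the two remaining pairs we need two elementary bounds. First, suppose that
$|F(p)|\le e^{\tv p}$ whenever $|\im p|\le\frac12$. Let $|\im p|\le\frac14$, let $q$ be
the initial value of $p$, and let $v=\tv p$. Then
\begin{equation}\label{e:Taylor}
|F(p)-F(0)|\le C(|q|+v)e^v\;,\qquad
|F(p)-F(0)-\fb(F)\,q\cdot q|\le C(|q|^3+v)e^v\;,
\end{equation}
the second bound for symmetric $F$. Indeed, if $v\le\frac18$, the function
$\lambda\mapsto F(q+\lambda(p-q))$ is holomorphic and bounded for
$|\lambda|\le1/(4v)$, so $|F(p)-F(q)|\le Cve^v$. For $v>\frac18$ this is trivial. The
expansion of $F(q)$ follows from Cauchy's estimate for small $q$, and is trivial
otherwise.

Second, let $p$ be a momentum path on $[0,1)$ or $[0,2)$, and let $\Delta$ be a subset
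of this interval of measure at least $\frac12$. Since $\inf|p|\ge\sup|p|-\tv p$, we
have
\begin{equation}\label{e:gauss}
\Bigl|\exp\Bigl(-\frac{\bar\nu}2\int_\Delta p\cdot p\Bigr)\Bigr|
\le C\exp\bigl(-c(\sup|p|-\tv p)_+^2\bigr)\;.
\end{equation}

For $(n,l)=(1,1)$ there are $M$ placements of $K_1$, and in each of them the
Brownian factors satisfy \eqref{e:gauss}. Let $q_i$ and $v_i$ be the initial value
and the variation of $\tilde p$ in the $i$th block. Then $|q_i|\le M^{-\zeta}\sup|p|$
and $\sum_iv_i\le M^{-\zeta}\tv p$. The remainders in the second bound of
\eqref{e:Taylor} therefore contribute at most
\[
C\|K_1\|\bigl(M^{1-3\zeta}(1+\tv p)^3+M^{-\zeta}\tv p\bigr)e^{\tv p/4}
\le CM^{-1/2}\|K_1\|e^{\tv p}\;.
\]
Since $\fl_0(K)=\fl_2(K)=0$, we have
$|K_1(0)|+|\fb(K_1)|\le C\sum_{l\ge2}\|K_l\|\le CA^{-2}\|K\|$. The Taylor polynomials
thus contribute at most $C_MA^{-1}\|K\|$ to $\|\cD K\|$.

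For $(n,l)=(2,2)$ there is a single placement. Since $\fl_1(K)=0$, we have
$|K_2(0)|\le2A^{-3}\|K\|$. By \eqref{e:gauss} and the first bound in
\eqref{e:Taylor}, the contribution to $\|\cD K\|$ is at most
$C(A^{-1}+M^{-1/2})\|K\|$.
\end{proof}

\subsection{Convergence to the fixed point}

\begin{proposition}\label{p:flow}
For $g$ small, the step can be iterated up to level $N$, and
$S^{(j)}=G_{\nu_j}+K^{(j)}$ with $\nu_j\in I$ and $\|K^{(j)}\|\lesssim g$. For each
real step function $p$, the limit $\hat Q(p)=\lim_{\eps\to0}Q^\eps(e_p)$ exists and is
independent of $\nu$ and $\chi$. Moreover,
\begin{equation}\label{e:nearBM}
\lim_{\beta\to0}\ \sup_pe^{-\tv p}\Bigl|\hat Q(p)-e^{-\frac{\nu_*}2\int_0^1|p|^2}\Bigr|=0\;.
\end{equation}
\end{proposition}

\begin{proof}
The measure $\fm_j$ added at level $j$ is
$g\hat R_1(s'-s,k)\chi(\eps_jk)^2\,ds\,ds'\,dk$, restricted to the new pairs. At level
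$0$ it is supported in $|k|\le M^\zeta$. At levels $j\ge1$ the new pairs satisfy
$1/M<s'-s<2$. Since $\kappa>1$ and $\varrho_1$ decays exponentially, we get
\[
\|\fm_j\|\lesssim g\;,\qquad\|\fm_j-\fm_\infty\|\lesssim gM^{-\zeta j}\;,
\]
where $\fm_\infty$ is the measure for $j\ge1$ with $\chi$ replaced by $1$.

Let $\psi(u)$ be the measure of the set of $s\in[0,1)$ for which $s$ and $s+u$ are
neighbours. Use polar coordinates and the variable $y=|k|^\kappa u$ in
Proposition~\ref{p:step}(iii). For $\fm=\fm_\infty$, the right hand side becomes
\[
-g\frac{\bar\nu^2|\mathbb S^{d-1}|}{d\kappa}\int_{1/M}^2\frac{\psi(u)-\psi(Mu)}{u^{2\zeta}}
\int_0^\infty y^{1+2\zeta}\varrho_1(y)\,e^{-\bar\nu y^{2\zeta}u^{1-2\zeta}/2}\,dy\,du\;.
\]
We have $2\zeta=1+O(g)$, and $\int_0^\infty(\psi(u)-\psi(Mu))\,du/u=\log M$ by
Frullani's formula. The last display is therefore $-g\nu\Phi(\nu)\log M+O(g^2)$, and
this expansion can be differentiated in $\nu$. Set
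$f(\nu)=\nu(\sigma-\Phi(\nu))\log M$. Proposition~\ref{p:step} and Cauchy's estimates
show that, as long as $\nu_{j-1}\in I$,
\begin{align*}
\|K^{(j)}\|&\le\tfrac14\|K^{(j-1)}\|+O\bigl(\|K^{(j-1)}\|^2+g\bigr)\;,\\
\nu_j&=\nu_{j-1}+gf(\nu_{j-1})+O\bigl(g\|K^{(j-1)}\|+g^2+gM^{-\zeta j}\bigr)\;.
\end{align*}
The first line gives $\|K^{(j)}\|\lesssim g$ by induction.

Choose $\delta>0$ so small that $I_*=[\nu_*-2\delta,\nu_*+2\delta]$ lies in $I$ and
$f'\le-2c_*<0$ on $I_*$. For $g$ small, and $j$ larger than some $j_0$ independent of
$g$, the error in the second line is less than half of $g|f(\nu_{j-1})|$ whenever
$|\nu_{j-1}-\nu_*|\ge\delta$. The first $j_0$ steps move $\nu_j$ by $O(g)$. Each later
step has size $O(g)$, and moves $\nu_j$ towards $\nu_*$ by at least a constant times
$g$ if it starts at distance at least $\delta$. Hence $\nu_j$ stays in $I$, and
$\nu_j\in I_*$ for all $j\ge j_1$, where $j_1$ depends on $g$ but not on $\eps$.

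For $\nu\in I_*$, $\|K\|\lesssim g$ and $\fm=\fm_\infty$, the same proposition gives,
with a constant $C_*\lesssim1$,
\[
|\partial_\nu\nu'|\le1-c_*g\;,\qquad\|\partial_K\nu'\|+\|\partial_\nu K'\|\le C_*g\;,\qquad
\|\partial_KK'\|\le\tfrac12\;.
\]
On this convex set, the map therefore has Lipschitz constant at most $1-c_*g/2$ for
the norm $|\nu|+\frac{c_*}{2C_*}\|K\|$.

Now take two runs, with possibly different $\eps$, $\nu$ and $\chi$, and with top
levels $N\le N'$. Compare them over their last $\lfloor N/2\rfloor$ steps. If
$N\ge2j_1$, their final states are at distance
$O((1-c_*g/2)^{N/2}+M^{-\zeta N/2})$. So $(\nu_N,K^{(N)})$ converges as $\eps\to0$, and
the limit is independent of $\nu$ and $\chi$. The same follows for
$S_1^{(N)}(p)/S_1^{(N)}(0)$. Since $\delta$ can be taken arbitrarily small as $g\to0$,
we also obtain \eqref{e:nearBM}.
\end{proof}

\section{The main factorisation theorem}\label{s:factor}

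Fix $0\le\ell\le N$. A \emph{specification} consists of a number $g'\in[0,10g]$ and,
for each of the four replicas, of $\ell_i\in\{\ell,\ell+1\}$ and $t_i\in[0,1]$. We
associate to it the mutual interaction
\begin{equation}\label{e:V}
V=g'\sum_{i<i'}\int_0^{t_i}\!\!\int_0^{t_{i'}}\!\!\int_{|k|\le M^{\zeta(\ell_i\wedge\ell_{i'})}}
e^{\ii k\cdot(\omega^i_s-\omega^{i'}_{s'})}\hat R(s-s',k)\chi(\eps k)^2\,dk\,ds'\,ds
\end{equation}
and, for real $p=(p^1,\dots,p^4)$, the moment
\[
\cM(p)=(Q^\eps)^{\otimes4}\Bigl(\exp\Bigl(\ii\int_0^1p\cdot d\omega+V\Bigr)\Bigr)\;.
\]
When $g'=g$, a Gaussian computation gives
$\cM(p)=\E\prod_iZ^{t_i}_{\ell_i}(e_{p^i})$.

\begin{proposition}\label{p:replica}
The following bounds hold uniformly in $\ell\le N$ and in the specification.
\begin{enumerate}
\item $\cM(0)\lesssim\Lambda^{2\ell}$.
\item If $t_i\ge\tau_\ell$ for all $i$, and $\tilde\cM$ is obtained by permuting the
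$\ell_i$ while keeping $g'$ and the $t_i$ fixed, then
$|\cM(p)-\tilde\cM(p)|\lesssim\Lambda^{2\ell}2^{-\ell/2}e^{\tv p}$.
\item For $u\le\tau_\ell$ and $v\in\R^d$ with $|v|\le\frac12$, one has
$Q^\eps\bigl(\exp(\tau_\ell^{-\zeta}v\cdot\omega_u)\bigr)\lesssim\Lambda^\ell$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t:factor}]
For $\ell>N$ we have $\xi^\eps_\ell=\xi^\eps$, and the left hand side vanishes. For
$\ell\le N$, its square is a sum of four moments with signs $+,-,-,+$. All of them are
evaluated at $(p,0,-p,0)$ and have $(t_i)=(1,\tau,1,\tau)$. In each of them, $(\ell_i)$
is a permutation of $(\ell,\ell,\ell+1,\ell+1)$. It suffices to apply
Proposition~\ref{p:replica}(ii) twice.
\end{proof}

To prove the proposition, we include $V$ in the renormalisation. Since $V$ depends on
the positions of the paths, and not only on their increments, the entries of our
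families become operators.

\paragraph{Operator families.}
Let $j_*=N-\ell$. For $j\ge j_*$, let $V^{(j)}_{a,b}$ be the part of \eqref{e:V} in
which, in the units of level $j$, the times $s,s'\in[a,b)$ are neighbours and
$|k|\ge1$. For $j<j_*$, set $V^{(j)}=0$. With the same constants as in \eqref{e:P},
define operators on $L^2(\R^D)$ by
\begin{equation}\label{e:op}
\bigl(\mathsf P^{(j)}_{a,b}(p)f\bigr)(x)=\gamma_je^{-\alpha_j(b-a)}\,
\bE\Bigl[e^{\ii\int_a^bp\cdot d\omega+U^{(j)}_{a,b}+V^{(j)}_{a,b}}f(\omega_b)\,\Big|\,\omega_a=x\Bigr]\;.
\end{equation}
Without $V$, this is the Fourier multiplier with symbol
$\eta\mapsto P^{(j)}_{a,b}(p+\eta)$. We identify all elements of $\cA$ with multipliers
in this way.

For a ball $O$, let $r_O$ be the minimum of $1$ and its radius, and let $\Pi_O$ be the
projection onto frequencies in $O$. We consider operator-valued functions $J$ of $p$
such that $J(p+q)=e^{-\ii q\cdot x}J(p)e^{\ii q\cdot x}$ for $q\in\R^D$, with the norm
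\[
\|J\|=\sup_p\,\sup_{O,O'}\ e^{-\tv p}\,(r_Or_{O'})^{-3/2}\,\|\Pi_OJ(p)\Pi_{O'}\|_{L^2\to L^2}\;.
\]
Large balls show that this controls the operator norm. Let $\cJ$ be the space of
families of such functions with $\|J\|_A<\infty$, with no symmetry or translation
invariance required. Multipliers commute with $\Pi_O$, so $\cA\oplus\cJ$ is a Banach
algebra in which $\cJ$ is an ideal.

The mutual interaction added in one step is described by a measure $\fn(ds,ds',dk)$
for each pair $i<i'$. Multiplication by it acts on an entry $F$ over $[a,b)$ by
\begin{equation}\label{e:cV}
(\cV F)(p)=\sum_{i<i'}\int e^{\ii k\cdot(x^i-x^{i'})}\,
F\bigl(p+k^{[i]}\mathbf 1_{[a,s)}-k^{[i']}\mathbf 1_{[a,s')}\bigr)\,\fn(ds,ds',dk)\;.
\end{equation}
As before, $\cV_c$ is the part with both times in $[c,c+1)$, and $\cV'_c$ the part with
the two times on opposite sides of $c$. We set
\[
\|\fn\|=\sup r_O^{-3}\int_{s\in[a,a+1),\,k\in O}e^{2|k|}\,|\fn|(ds,ds',dk)\;,
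\]
where the supremum is over the pairs of replicas, the blocks and the balls
$O\subset\R^d$.

\paragraph{Boundary families.}
Our replicas all start at the origin. Evaluating \eqref{e:op} at $a=0$ and $x=0$ gives
a linear functional of $f$, of the form
\begin{equation}\label{e:functional}
f\mapsto(2\pi)^{-D}\int W(p+\eta)\hat f(\eta)\,d\eta\;,
\end{equation}
where $W(p)$ is its value at $f=1$. Let $\cB$ be the space of sequences $B=(B_n)$, with
$B_n$ a scalar function of a momentum path on $[0,n)$, such that
\[
\|B\|=\sum_{n\ge1}A^{n-1}\sup_pe^{-\tv p}\|B_n(p+\cdot)\|_{L^2(\R^D)}<\infty\;.
\]
Through \eqref{e:functional}, the entries are the holomorphic families of bounded
functionals for which replacing $p$ by $p+q$ amounts to replacing $f$ by
$e^{\ii q\cdot x}f$. (Holomorphy in $q$ makes the representing function smooth, so it
can be evaluated at $\eta=0$.) Composition thus makes $\cB$ a right module over
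$\cA\oplus\cJ$, with $\|BF\|\le\|B\|\|F\|$. By the mean value property in the constant
directions, there is $C_0\ge1$, independent of $M$ and $A$, such that
\begin{equation}\label{e:point}
|B_1(p)|\le C_0\|B\|e^{\tv p}\quad\text{for }|\im p|\le\tfrac12\;,\qquad
\|G_\nu\|_\cB\le C_0\quad\text{for }\nu\text{ near }I\;.
\end{equation}

Let $\mathsf S^{(j)}$ be the irreducible part of $\mathsf P^{(j)}$, and let $B^{(j)}_n$
be the evaluation of $\mathsf S^{(j)}_{0,n}$ at $x=0$. Formulae
\eqref{e:flat}--\eqref{e:gauge} express identities between signed measures on paths.
They therefore hold for $\mathsf S$, with $\cU+\cV$ in place of $\cU$ and with space
rescaled in \eqref{e:flat}. Evaluating them at $x=0$ replaces the first factor of each
product by an entry of $B$, and removes the exponential from \eqref{e:cV}. One step
thus maps
\[
\mathsf S=G_\nu+K+J\ \longmapsto\ \mathsf S'=G_{\nu'}+K'+J'\;,\qquad B\longmapsto B'=\cT B\;,
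\]
where $\nu',K'$ are as in Section~\ref{s:step}, and $\cT$ is linear.

\begin{lemma}\label{l:ext}
Given $\theta>0$, the following holds for $M$ large, then $A$ large, then $g$ small.
Let $\nu\in I$, $\|K\|+\|\fm\|+\|\fn\|\lesssim g$ and $\|J\|\le\sqrt g$. Let
$(\tilde J,\tilde\fn)$ be a second such input, with the same $\nu,K,\fm$.
\begin{enumerate}
\item $\|J'-\tilde J'\|\le\theta\|J-\tilde J\|+O(\|\fn-\tilde\fn\|)$, and $J'=0$ if $J$
and $\fn$ vanish.
\item $\|\cT B-B_1(0)G_{\nu'}\|\le\theta\|B\|$ for all $B\in\cB$.
\item $\|\cT-\tilde\cT\|\lesssim\|J-\tilde J\|+\|\fn-\tilde\fn\|$.
\end{enumerate}
\end{lemma}

We prove the lemma at the end of the section.

\begin{proof}[Proof of Proposition~\ref{p:replica}]
Let $\fn_j$ be the mutual interaction added at level $j$. It vanishes for $j<j_*$, and
is supported in $1\le|k|\le M^\zeta$ for $j=j_*$. For $j>j_*$, it is supported where
$|k|\ge1$ and either $|k|<M^\zeta$ or $|s-s'|>1/M$. After integration over the times, it
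therefore has a density $O(ge^{-3|k|})$ in $k$. As $d\ge3$, this gives
$\|\fn_j\|\lesssim g$. By Lemma~\ref{l:ext}(i), $\|J^{(j)}\|\lesssim g$ at all levels.

The measures of the two specifications in (ii) differ only where
$|k|\ge M^{\zeta(j-j_*)}$. For $j>j_*$ this forces $|s-s'|>1/M$, so the exponential decay
of $\varrho_1$ yields $\|\fn_j-\tilde\fn_j\|\lesssim4^{-(j-j_*)}$. Write $\cT_j$ for the
operator leading to level $j$. Parts (i) and (iii) of the lemma give
\begin{equation}\label{e:Tdiff}
\|\cT_j-\tilde\cT_j\|\lesssim2^{-(j-j_*)}\;,\qquad j\ge j_*\;.
\end{equation}

Set $w_j=B^{(j)}_1(0)>0$, $b^{(j)}=B^{(j)}/w_j$ and $\lambda_j=w_j/w_{j-1}$. We start from
$b^{(-1)}=G_{\nu_{-1}}$. Choose $\theta$ small, depending only on $C_0$. By
Lemma~\ref{l:ext}(ii), \eqref{e:point} and induction,
\begin{equation}\label{e:cone}
\|b^{(j)}\|\le2C_0\;,\qquad|\lambda_j-1|\le2C_0^2\theta\;,\qquad
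\Lambda^{-1}\le\lambda_j\le\Lambda\;.
\end{equation}
Let $w^0_j$ be the value of $w_j$ when $g'=0$, so that $w_j=w_j^0$ for $j<j_*$. At level
$N$, only the modes $|k|<1$ of \eqref{e:V} are missing. Hence
\begin{equation}\label{e:Mrep}
\cM(p)=\frac{w_N}{w_N^0}\,\bigl(e^{\cV_<}b^{(N)}_1\bigr)(p)\;,
\end{equation}
where $\cV_<$ is \eqref{e:cV} for these modes, at $x=0$. It integrates over bounded real
shifts of $p$ against a measure of mass $O(g)$, and it does not depend on the $\ell_i$.
Since $w_N/w^0_N\le\Lambda^{2(\ell+1)}$ by \eqref{e:cone}, this proves (i).

For (ii), note that $b^{(j)}_1(0)-\tilde b^{(j)}_1(0)=0$. By Lemma~\ref{l:ext}(ii),
$\cT_{j+1}$ therefore contracts the difference $b^{(j)}-\tilde b^{(j)}$ by a factor
$\theta$. With \eqref{e:cone}, it follows that
\[
\|b^{(j)}-\tilde b^{(j)}\|+|\lambda_j-\tilde\lambda_j|
\le C\theta\|b^{(j-1)}-\tilde b^{(j-1)}\|+C\|\cT_j-\tilde\cT_j\|\;.
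\]
The two sequences agree below level $j_*$. If $C\theta\le\frac14$, then \eqref{e:Tdiff}
shows that the left hand side is $O(2^{-(j-j_*)})$. Now let $j^*=N-\lfloor\ell/2\rfloor$.
The first block at this level is the macroscopic interval $[0,\tau_\ell)$, on which the
$t_i$ play no role. Relabelling the replicas shows that $w_{j^*}=\tilde w_{j^*}$. Since
$j^*-j_*\ge\ell/2$, we conclude that
\[
|w_N/\tilde w_N-1|+\|b^{(N)}-\tilde b^{(N)}\|\lesssim2^{-\ell/2}\;.
\]
Inserting this into \eqref{e:Mrep} proves (ii).

For (iii), take $g'=0$. The exponential in (iii) depends only on the path in the first
block of level $j^*$. Inserting it replaces $B^{(j^*)}(p)$ by
$B^{(j^*)}(p-\ii v^{[1]}\mathbf 1_{[0,u/\tau_\ell)})$ and changes nothing else. If
$j^*=N$, we conclude by \eqref{e:point}. Otherwise, note that the next step only
evaluates this function where $|\im p|\le M^{-\zeta}\le\frac14$. Its output is thus an
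element of $\cB$ of norm $O(w_{j^*})$. The norms $|B_1(0)|+\|B-B_1(0)G_{\nu_j}\|$ are
uniformly equivalent to $\|B\|$. By Lemma~\ref{l:ext}(ii), each later step increases
them by a factor at most $1+C\theta\le\Lambda$. Dividing by
$w_N\ge\Lambda^{-(N-j^*)}w_{j^*}$ gives the bound
$O(\Lambda^{2(N-j^*)})=O(\Lambda^\ell)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:ext}]
We first show that $\cV_c$ and $\cV_c'$ map entries of $\cA\oplus\cJ$ to entries of
$\cJ$, with norm at most $C\|\fn\|$. The shift in \eqref{e:cV} increases $\tv p$ by at
most $2|k|$. For entries of $\cJ$ the claim follows, because multiplication by
$e^{\ii k\cdot(x^i-x^{i'})}$ translates frequency balls.

If $F$ is a multiplier, then in Fourier variables $(\cV_cF)(p)$ is dominated by
$e^{\tv p}\|F\|$ times the convolution with a positive measure $\pi$ on $\R^D$. This
measure is a sum of images of $e^{2|k|}|\fn|$ under the maps
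$k\mapsto k^{[i]}-k^{[i']}$, so that $\pi(O)\le C\|\fn\|r_O^3$ for all balls. By Schur's
test, the convolution maps $L^2(O')$ to $L^2(O)$ with norm at most
$C\|\fn\|(r_Or_{O'})^{3/2}$, as required. The same argument applies to $\cV'_c$. On
entries of $\cB$ these operators only shift $p$, and again have norm at most $C\|\fn\|$.

Rescaling space costs at most a factor $C_M$ in the norms of $\cJ$ and $\cB$. The first
paragraph of the proof of Proposition~\ref{p:step} therefore applies unchanged, with $J$
and $B$ counted as non-Brownian factors. It shows that $J'$ and $\cT$ are bounded
holomorphic functions of $(K,J,\fm,\fn)$ on a ball independent of $g$. This gives (iii).
By Cauchy's estimates, it remains to check the following at the origin, where $\cT=\cD$
and $\partial_JJ'=\cD$:
\[
\|\cD J\|\le\tfrac\theta2\|J\|\;,\qquad\|\cD B-B_1(0)G_{\bar\nu}\|\le\tfrac\theta2\|B\|\;.
\]
As in Lemma~\ref{l:linear}, all pairs $(n,l)$ other than $(1,1)$ and $(2,2)$ contribute at
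most $C_MA^{-1/3}$ times the norm of the input.

Consider $\cD J$ and the pair $(1,1)$, with $J$ in the $i$th of the $M$ blocks. By
Jensen's inequality, the Brownian factors to its left form a multiplier bounded by
$Ce^{-c(i-1)|\eta+\bar p|^2}$, where $\bar p$ is the average of $\re\tilde p$ over these
blocks. For $i\ge2$, split this multiplier into shells of width $i^{-1/2}$ around
$-\bar p$. The $m$th piece has norm at most $Ce^{-cm^2}$, and is supported in a ball of
radius $mi^{-1/2}$. A ball of radius $\rho$ in the new units has radius $\rho M^{-\zeta}$
in the old ones, and
\[
\min\bigl(\rho M^{-\zeta},mi^{-1/2}\bigr)\le Cm\,i^{-1/2}\min(\rho,1)\;.
\]
Summing over $m$, we gain a factor $Ci^{-3/4}$ in the norm of $\cJ$, and for $i=1$ this
bound is trivial. The same argument on the right gains $C(M+1-i)^{-3/4}$. The total is
\[
C\sum_{i=1}^Mi^{-3/4}(M+1-i)^{-3/4}\le CM^{-1/2}\;.
\]
For $(2,2)$ there is one placement, with $M-1$ Brownian blocks on each side, which gives
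$CM^{-3/2}$.

For $\cD B$, the pair $(2,2)$ does not occur, because $B$ is the first factor. The
contribution of $(1,1)$, minus $B_1(0)G_{\bar\nu}$, is
\[
\bigl(B_1-B_1(0)G_\nu\bigr)(\tilde p|_{[0,1)})\,
\exp\Bigl(-\frac{\bar\nu}2\int_{1/M}^1p\cdot p\Bigr)\;.
\]
The first factor vanishes at $p=0$. By \eqref{e:point}, \eqref{e:Taylor} and
\eqref{e:gauss}, the product is at most
\[
CM^{-1/2}\|B\|\,(|p(0)|+\tv p)\,e^{\tv p/4}\exp\bigl(-c(|p(0)|-\tv p)_+^2\bigr)\;.
\]
Replacing $p$ by $p+\eta$ and taking the $L^2$ norm in $\eta$ gives at most
$CM^{-1/2}\|B\|e^{\tv p}$. We conclude by taking first $M$ and then $A$ large.
\end{proof}

\section{Proof of the main results}\label{s:proofs}

We fix $M\ge2^{10}$ and $A$ such that the results above hold. The law of $\xi^0$ is
invariant under $\xi^0\mapsto\lambda^\kappa\xi^0(\lambda^\kappa\cdot,\lambda\cdot)$, and this
change of variables replaces $\eps$ by $\eps/\lambda$. It is therefore enough to consider
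$t=1$. For $h_0=0$, the height $h_\eps(1,x)$ differs from $\log Z_{N+1}(x)$ by a
deterministic constant. We write
\[
\mu^\tau_{\ell,x}(F)=Z^\tau_\ell(x;F)/Z^\tau_\ell(x)\;,\qquad
H_\ell(\varphi)=\scal{\log Z_\ell-\E\log Z_\ell,\varphi}\;,
\]
so that $\mu_{N+1,x}=\mu^\eps_{1,x}$. We show that these quantities are Cauchy in $\ell$,
uniformly in $\eps$, and that they converge as $\eps\to0$ for fixed $\ell$.

\subsection{Main convergence result}

\begin{lemma}\label{l:moments}
For all $\ell\ge0$ and $\tau\in[0,1]$, one has
$\E(Z^\tau_\ell)^2+\|1/Z_\ell^\tau\|_4\lesssim\Lambda^{2\ell}$. Consequently,
$\E|\log Z^\tau_\ell|^r\lesssim_r\Lambda^{2\ell}$ for every $r\ge1$, and for deterministic
$F\ge0$,
\begin{equation}\label{e:CS}
\E\,\mu^\tau_\ell(F)\lesssim\Lambda^\ell\,Q^\eps(F^2)^{1/2}\;.
\end{equation}
\end{lemma}

\begin{proof}
Write $Z=Z^\tau_\ell$. Let $Z'$ be defined by \eqref{e:Z} with $\sqrt{10}\beta$ in place of
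$\beta$, but with the same $Q^\eps$. Proposition~\ref{p:replica}(i), with $t_3=t_4=0$,
bounds both $\E Z^2$ and $\E Z'^2$ by $O(\Lambda^{2\ell})$.

Let $T_\rho$ be the operator that multiplies the $n$th Wiener chaos by $\rho^n$. Borell's
reverse hypercontractivity \cite{Bor} states that, for $Y>0$ and non-zero $r<r'<1$,
\[
\bigl(\E(T_\rho Y)^r\bigr)^{1/r}\ge\bigl(\E Y^{r'}\bigr)^{1/r'}\qquad
\text{if }0\le\rho\le\sqrt{(1-r')/(1-r)}\;.
\]
We have $Z=T_\rho Z'$ with $\rho^2=1/10$. Taking $r=-4$ and $r'=1/2$ gives
$\|1/Z\|_4\le(\E\sqrt{Z'})^{-2}$. This is at most $\E Z'^2$, since
$1=\E Z'\le(\E\sqrt{Z'})^{2/3}(\E Z'^2)^{1/3}$.

The bound on the logarithm follows from $|\log Z|^r\lesssim_rZ+1/Z$. For \eqref{e:CS}, use
$\mu_\ell^\tau(F)\le Z^{-1/2}Z(F^2)^{1/2}$, the Cauchy--Schwarz inequality, and
$\E Z(F^2)=Q^\eps(F^2)$.
\end{proof}

\begin{proposition}\label{p:approx}
Uniformly in $\eps$ and $\ell$, for all real $p$, $r\ge1$ and $\varphi\in C_c(\R^d)$,
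\begin{align}
\|\mu_{\ell+1}(e_p)-\mu_\ell(e_p)\|_1&\lesssim2^{-\ell/5}e^{\tv p}\;,\label{e:mudiff}\\
\E|H_{\ell+1}(\varphi)-H_\ell(\varphi)|^r&\lesssim_{r,\varphi}2^{-\ell/20}\;.\label{e:Hdiff}
\end{align}
\end{proposition}

\begin{proof}
By Theorem~\ref{t:factor} with $\tau=1$, Lemma~\ref{l:moments} and H\"older's inequality,
the left hand side of \eqref{e:mudiff} is $O(\Lambda^{5\ell}2^{-\ell/4}e^{\tv p})$. This is
the claimed bound.

For \eqref{e:Hdiff}, let $\tau=\tau_\ell$. Apply the inequality
$|\log y-\log y'|\le|y-y'|/\sqrt{yy'}$ to $y=Z_{\ell+1}Z_\ell^\tau$ and
$y'=Z_\ell Z^\tau_{\ell+1}$. The same estimates give
\begin{equation}\label{e:local}
\Bigl\|\log\frac{Z_{\ell+1}(x)}{Z_\ell(x)}-\log\frac{Z^\tau_{\ell+1}(x)}{Z^\tau_\ell(x)}\Bigr\|_1
\lesssim2^{-\ell/5}\;.
\end{equation}
The partition functions with the short horizon $\tau$ decorrelate quickly in space. More
precisely, we claim that
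\begin{equation}\label{e:varbound}
\Var\scal{\log Z^\tau_{\ell'},\varphi}\lesssim_\varphi2^{-\ell}\;,\qquad\ell'\in\{\ell,\ell+1\}\;.
\end{equation}

The derivative of $\scal{\log Z^\tau_{\ell'},\varphi}$ with respect to the noise
$\xi^\eps_{\ell'}$ at time $1-u$ is $\beta\pi_u$ for $u\le\tau$, where
\[
\pi_u=\int\varphi(x)\,\mu^\tau_{\ell',x}(x+\omega_u\in\cdot)\,dx\;.
\]
We have $\int|\hat R(u,k)|\,du\lesssim|k|^{\kappa-d}$. With $\rho=M^{-\zeta\ell'}$, the
Gaussian Poincar\'e inequality and Young's inequality in time bound the variance by a
constant times
\[
\int_0^\tau\E\int|k|^{\kappa-d}e^{-\rho^2|k|^2}|\hat\pi_u(k)|^2\,dk\,du
\lesssim\int_0^\tau\E\iint\frac{|\pi_u|(dy)\,|\pi_u|(dy')}{(\rho+|y-y'|)^\kappa}\,du\;.
\]
For $y=x+\omega_u$ and $y'=x'+\omega'_u$, the kernel is at most
\[
2^\kappa|x-x'|^{-\kappa}+\rho^{-\kappa}\bigl(\mathbf 1_{|x-x'|\le4|\omega_u|}
+\mathbf 1_{|x-x'|\le4|\omega'_u|}\bigr)\;.
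\]
By \eqref{e:CS} and Proposition~\ref{p:replica}(iii),
$\E\mu^\tau_{\ell'}(|\omega_u|^d)\lesssim\Lambda^{2\ell}\tau^{d\zeta}$. (We may assume
$\ell\le N$, since \eqref{e:Hdiff} is trivial otherwise.) As $\kappa<d$, integration in $x$
and $x'$ bounds the variance by a constant times
$\tau(1+M^\ell\Lambda^{2\ell}\tau^{d\zeta})$. Now $\tau\lesssim M^{-\ell/2}$, and
$d\zeta\ge7/5$ for small $g$. The bound is therefore $O(\Lambda^{2\ell}M^{-\ell/5})$, which
proves \eqref{e:varbound}.

Let $Y=H_{\ell+1}(\varphi)-H_\ell(\varphi)$. By \eqref{e:local} and \eqref{e:varbound},
$\E|Y|\lesssim_\varphi2^{-\ell/5}$. By Lemma~\ref{l:moments},
$\E|Y|^{2r-1}\lesssim_{r,\varphi}\Lambda^{2\ell}$. The Cauchy--Schwarz inequality now yields
\eqref{e:Hdiff}.
\end{proof}

\begin{lemma}\label{l:fixed}
For fixed $\ell$, $x$ and real $p$, the random variable $Z_\ell(x;e_p)$ converges in
$L^2(\Omega)$ as $\eps\to0$. The limit is independent of $\nu$ and $\chi$.
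\end{lemma}

\begin{proof}
Let $Z$ and $Z'$ be this variable for two sets of data $(\eps,\nu,\chi)$ and
$(\eps',\nu',\chi')$, with path measures $Q$ and $Q'$. Then $\E[Z\overline{Z'}]$ is the
expectation under $Q\otimes Q'$ of
\[
e_p(\omega)\overline{e_p(\omega')}\exp\Bigl(g\int_{[0,1]^2}\int_{|k|\le M^{\zeta\ell}}
e^{\ii k\cdot(\omega_s-\omega'_{s'})}\hat R(s-s',k)\chi(\eps k)\chi'(\eps'k)\,dk\,ds\,ds'\Bigr)\;.
\]
On the domain of integration, $|\hat R|\,dk\,ds\,ds'$ is a finite measure. Expand the
exponential. Each term is an integral of products $Q(e_{p_1})\overline{Q'(e_{p_2})}$ with
real step functions $p_1,p_2$. These products are bounded by $1$, and they converge
pointwise by Proposition~\ref{p:flow}. By dominated convergence, $\E[Z\overline{Z'}]$ has a
limit as $\eps,\eps'\to0$, which is the same for all choices of $\nu,\nu',\chi,\chi'$. Hence
$\E|Z-Z'|^2\to0$.
\end{proof}

\subsection{Proof of Theorems~\ref{t:polymer} and~\ref{t:main}}

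\begin{proof}[Proof of Theorem~\ref{t:polymer}]
By Lemmas~\ref{l:moments} and~\ref{l:fixed}, $\mu_\ell(e_p)$ converges in probability for
each $\ell$. Together with \eqref{e:mudiff}, this shows that $\mu^\eps_{1,x}(e_p)$ converges
in $L^1(\Omega)$, to a limit independent of $\nu$ and $\chi$.

For the random variable $X$ in \eqref{e:Z} we have $\E X^2\lesssim M^\ell$, uniformly in the
path. Hence
\[
\|\mu_\ell(e_p)-Q^\eps(e_p)\|_1\le2\sup_\omega\bigl\|e^{\beta X-\frac12\beta^2\E X^2}-1\bigr\|_1
\lesssim_\ell\beta\;.
\]
The constant in \eqref{e:mudiff} is independent of $\beta$. We use \eqref{e:nearBM}, and let
first $\beta\to0$ and then $\ell\to\infty$. This gives
\begin{equation}\label{e:smallbeta}
\lim_{\beta\to0}\ \sup_pe^{-\tv p}\lim_{\eps\to0}
\Bigl\|\mu^\eps_{1,x}(e_p)-e^{-\frac{\nu_*}2\int_0^1|p|^2}\Bigr\|_1=0\;.
\end{equation}
Both assertions are now proved for trigonometric polynomials.

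For $|q|\le1$ and any $\ell$, the bounds \eqref{e:mudiff} and \eqref{e:CS}, together with the
case $\ell=0$ of Proposition~\ref{p:replica}(iii), give
\[
|1-\E\mu^\eps_{1,x}(e^{\ii q\cdot\omega_s})|\lesssim2^{-\ell/5}+\Lambda^\ell|q|\;.
\]
The laws of $\omega_s$ under $\E\mu^\eps_{1,x}$ are therefore tight, uniformly in $\eps$ and
$\beta$. A general $F$ is handled by approximating it, uniformly on large cubes, by
trigonometric polynomials with bounded supremum norm.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Lemmas~\ref{l:moments} and~\ref{l:fixed}, $H_\ell(\varphi)$ converges in every
$L^r(\Omega)$ for fixed $\ell$, to a limit independent of $\nu$ and $\chi$. By
\eqref{e:Hdiff}, so does $H_{N+1}(\varphi)$. This proves the convergence and (i) when
$h_0=0$. A general initial condition adds the term
$\log\mu^\eps_{1,x}(e^{h_0(x+\omega_1)})$ to $h_\eps(1,x)$. This term is bounded by
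$\sup|h_0|$, and it converges in probability for every $x$ by Theorem~\ref{t:polymer}. The
general case follows by dominated convergence.

For (ii), note that $h_\eps(\lambda^\kappa t,\lambda x)$ and $h_{\eps/\lambda}(t,x)$ have the
same law as fields when $h_0=0$, and let $\eps\to0$.

It remains to prove (iii). Realise $\xi^0$ as the image of a space-time white noise $W$ under
the Fourier multiplier $\mathsf K$ given by the square root of its spectral density. Let
$Y_\eps=H_{N+1}(\varphi)$ and $Y=H(1,\varphi)$. We show that if $Y$ is Gaussian, then it lies
in the first chaos, and then that its second chaos does not vanish.

Suppose that $Y$ is Gaussian with variance $v^2\ge0$. Let $Y^n$ be its conditional
expectation given the first $n$ coordinates of $W$ in an orthonormal basis. Since
$\varphi\ge0$, formula \eqref{e:FK} shows that $Y_\eps$ is a convex function of $W$. Hence
$Y^n$, an $L^2$ limit of convex functions on $\R^n$, has a convex version. By Jensen's
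inequality, $\E e^{\lambda Y^n}\le e^{\lambda^2v^2/2}$. Bounding $Y^n$ from below by a tangent
plane and letting $\lambda\to\infty$ shows that $|\nabla Y^n|\le v$ almost everywhere. Write
$Y^{[m]}$ for the component of $Y$ in the $m$th chaos. Letting $n\to\infty$ in
$\E|\nabla Y^n|^2\le v^2$, we get
\[
\sum_{m\ge1}m\|Y^{[m]}\|_2^2\le v^2=\sum_{m\ge1}\|Y^{[m]}\|_2^2\;.
\]
In particular $Y^{[2]}=0$.

Now choose a real unit vector $e\in L^2(\R^{1+d})$, with Fourier transform smooth and
compactly supported in $\{k\ne0\}$, such that $f=\mathsf Ke$ is non-zero for $\kappa=2$. Let
$f^\eps$ be $f$ with the cutoff $\chi(\eps k)$ applied, and set
$F^\eps_x(\omega)=\int_0^1f^\eps(1-s,x+\omega_s)\,ds$. Two Gaussian integrations by parts give
\begin{equation}\label{e:second}
\E\bigl[Y_\eps\,(W(e)^2-1)\bigr]=\beta^2\int\varphi(x)\,\E\Var_{\mu^\eps_{1,x}}(F^\eps_x)\,dx\;.
\end{equation}
Both $F_x^\eps$ and its square are integrals of functionals $e_p$, with $\tv p$ bounded,
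against measures of uniformly bounded mass. These measures converge in total variation as
$\eps\to0$ and $\kappa\to2$, uniformly in $x$. By \eqref{e:smallbeta}, as $\eps\to0$ and then
$\beta\to0$, the expected variance in \eqref{e:second} tends uniformly in $x$ to the variance
of $F^0_x$ for a Brownian motion with diffusivity $\nu_*$.

This last variance is positive. Indeed, $f$ is analytic, square integrable and non-zero, so
$F^0_x$ is a non-constant continuous functional of the path. The variance is also continuous
in $x$, and hence bounded below on the unit ball. By stationarity, we may assume that
$\varphi$ has positive integral over that ball. The integrand in \eqref{e:second} is
non-negative everywhere. For $\beta$ below a threshold independent of $\varphi$, we therefore
get $\E[Y(W(e)^2-1)]>0$. Thus $Y^{[2]}\neq0$, and (iii) follows.
\end{proof}

\end{document}
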